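# Anomalous dissipation by internal wave attractors: the vanishing viscosity limit with no-slip walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study forced linear internal waves with viscosity $\nu$ in a planar container with no-slip walls and Morse–Smale ray dynamics. The container may have corners, concave parts and holes. We prove that as $\nu\to0$ the response converges to the inviscid limiting absorption solution. The dissipation rate converges to a generically positive limit, which is the same for viscous and frictional damping. This proves the law predicted by Ogilvie and Lin in the two-dimensional setting formulated by Ogilvie. We also prove the sharp resolvent bound $\nu^{-1/3}$, identify the shear layer of width $\nu^{1/3}$ that carries the energy and the dissipation, and show that it forms on the time scale $\nu^{-1/3}$.

## 1. Introduction

### 1.1 The problem

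Let $\Omega\subset\mathbb R^2$ be a bounded domain with boundary $\Gamma$, and let $0<\lambda<1$. Small forced motions of a viscous, uniformly stratified fluid satisfy

$$\partial_tv+\nabla\varpi=\theta e_2+\nu_*\Delta v+e^{-i\lambda t}\mathbf F,\quad \partial_t\theta+v_2=0,\quad \operatorname{div}v=0,\quad v|_\Gamma=0. \tag{1}$$

The time-harmonic solution has $v=e^{-i\lambda t}(-\partial_{X_2}u,\partial_{X_1}u)$ and $\theta=v_2/(i\lambda)$. Put $\lambda'=\sqrt{1-\lambda^2}$, $x=\lambda X_1+\lambda'X_2$ and $y=\lambda X_1-\lambda'X_2$. Then

$$u_{xy}+i\nu A^2u=-\operatorname{div}g,\qquad \nabla u|_\Gamma=0. \tag{2}$$

Here $A=\partial_x^2+2a\,\partial_x\partial_y+\partial_y^2$, with $a=2\lambda^2-1$, is the physical Laplacian. Also $\nu=\nu_*/(4\lambda\lambda'^2)$ and $g_2dx-g_1dy=\frac{i}{2\lambda'}\mathbf F\cdot dX$. From now on we work in the coordinates $(x,y)$. Unmarked norms of functions are $L^2$ norms.

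Let $V_1$ consist of the $u\in H^1(\Omega)$ that are locally constant on $\Gamma$ and vanish on its outer component. Let $V=\{u\in V_1:\nabla u\in H^1_0\}$. If $\Omega$ is simply connected, these spaces are $H_0^1$ and $H_0^2$. For $\phi\in V$ put

$$\langle Pu,\phi\rangle=\int_\Omega u\bar\phi_{xy},\qquad \langle L_\nu u,\phi\rangle=\langle Pu,\phi\rangle+i\nu\int_\Omega Au\,A\bar\phi,\qquad \langle f_g,\phi\rangle=\int_\Omega g\cdot\nabla\bar\phi .$$

On $V$, the quantity $\langle Pu,u\rangle$ is real and $\|Au\|\asymp\|u\|_{H^2}$. So $L_\nu:V\to V^*$ has an inverse $R_\nu$, and

$$\|R_\nu r\|_{H^2}\le C\nu^{-1}\|r\|_{V^*}. \tag{3}$$

The solution of (2) and its **dissipation rate** are

$$u_\nu=R_\nu f_g,\qquad D_\nu=\nu\|Au_\nu\|^2 .$$

Replacing viscosity by linear friction, or equivalently adding a positive imaginary part to $\lambda^2$ in the inviscid equation, gives

$$u^\varepsilon_{xy}-i\varepsilon Au^\varepsilon=-\operatorname{div}g,\qquad u^\varepsilon\in V_1, \tag{4}$$

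tested against $V_1$. Its dissipation rate is $D^\varepsilon=\varepsilon\int(|u^\varepsilon_x|^2+2a\operatorname{Re}u_x^\varepsilon\bar u_y^\varepsilon+|u_y^\varepsilon|^2)$.

### 1.2 Previous results

Ogilvie and Lin [OL] conjectured that, in the presence of a wave attractor, the dissipation rate has a nonzero limit independent of the size and form of the damping. Ogilvie [O] formulated the no-slip problem (2) and supported the conjecture by formal matched asymptotics and numerics. His inner solution builds on Moore and Saffman [MS]. See [HFRL] for related asymptotics in an annulus. The rigorous results known to us are the following.

* **Models without boundary.** Colin de Verdière and Saint-Raymond [CS], and Dyatlov and Zworski [DZ], treated zeroth order operators on closed surfaces. Christianson, Wang and Wang [CWW] added a fixed damping term. For vanishing viscosity, Galkowski and Zworski [GZ] proved convergence of eigenvalues under analyticity assumptions. Frantz and Wrochna [FW] proved convergence of the forced response, resolvent bounds, and results at times of order $\nu^{-1/3-}$. They ask about extensions to domains with boundary.
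* **Containers without viscosity.** Dyatlov, Wang and Zworski [DWZ] proved the limiting absorption principle for smooth Morse–Smale domains that are *$\lambda$-simple*: each of $x|_\Gamma$ and $y|_\Gamma$ has just two critical points, both nondegenerate. Li [L] allowed characteristic corners.
* **Containers with viscosity.** Jézéquel and Wang [JW] treated real-analytic, $\lambda$-simple Morse–Smale domains. They proved invertibility in a $\nu$-independent complex neighbourhood of $\lambda$, with uniform estimates on a complex deformation of $\Omega$. They point to major difficulties in studying the limit on $\Omega$ itself and in the smooth category, and they leave the long-time behaviour open.

### 1.3 Hypotheses

A point of $\Gamma$ is *singular* if it is a corner or has a horizontal or vertical tangent. Otherwise it is *regular*. We assume:

**(G)** $\Gamma$ is a finite disjoint union of piecewise $C^\infty$ Jordan curves. The curvature is nonzero at smooth singular points. At a corner the one-sided tangents are neither horizontal nor vertical, and $\Gamma$ is locally a graph over the $x$-axis or the $y$-axis.

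A *chord* is a component of the intersection of $\Omega$ with a horizontal or vertical line. Exactly one chord of each kind ends at each regular point. A *ray* follows chords, changes kind at each regular point, and stops if it reaches a singular point. A *cycle* is a periodic ray, and its *multiplier* $\mu>0$ is the derivative of its return map. We assume:

**(D1)** There are finitely many cycles, all with $\mu\ne1$.

**(D2)** No ray runs from a singular point to a singular point.

**(D3)** Every infinite ray converges to a cycle.

An *attractor* is a cycle oriented so that $\mu<1$.

The Morse–Smale condition of [DWZ, JW] implies these hypotheses. Indeed, a ray violating (D2) would produce a characteristic periodic point, which is excluded in [DWZ, §2.1]. The same reasoning covers the quadrilaterals of [O] and the trapezoids of [M] whenever the four corners are the extreme points of $x$ and $y$ and the billiard map has periodic points, all hyperbolic and away from the corners.

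There are also examples with any number of holes. For almost every interior point, the four rays issuing from it are infinite, never return to it, and converge to attractors that miss it. Removing a small disc around such a point preserves the hypotheses.

**Coordinates near an attractor.** Let $\gamma$ be an attractor with vertices $q_0,\dots,q_p=q_0$. Let $C_k$ be the chord from $q_k$ to $q_{k+1}$, of length $\ell_k$, with $C_0$ vertical. We usually omit the index $\gamma$.

If $C_k$ points upward, put $(\sigma,l)=(x,y)-q_k$. If it points downward, change both signs. For horizontal chords, exchange the roles of $x$ and $y$. Both $\partial_x\partial_y$ and $A$ keep their form in $(\sigma,l)$.

Reflection maps $\sigma$ on one chord to $\sigma$ on the next by an increasing map. By symmetry it suffices to check this for an upward ray, which turns right at a wall of positive slope and left at a wall of negative slope.

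A smooth one-dimensional contraction with multiplier in $(0,1)$ is locally smoothly linearizable [S]. Hence there are smooth coordinates $s_k=s_k(\sigma)$ with $s_k(0)=0$ and $\kappa_k:=s_k'(0)>0$ such that, on $\Gamma$,

$$s_k=s_{k-1}\ \text{ near }q_k\quad(0<k<p),\qquad s_0=\mu s_{p-1}\ \text{ near }q_0 .$$

Define $\tau_0,\dots,\tau_p>0$ by $\tau_{k+1}=\tau_k+\kappa_k^3\ell_k$ and $\tau_p=\mu^{-3}\tau_0$. Let $S_k$ be the union of the chords near $C_k$ with $|s_k|<3$. On $S_k$ put $\tau=\tau_k+\kappa_k^3l$.

Multiplying all $s_k$ by a large constant makes these strips thin. We arrange that $\tau$ stays in a compact subset of $(0,\infty)$ and that the ends of the strips are regular arcs, disjoint for distinct vertices.

### 1.4 Results

Assume (G) and (D1)–(D3).

**Theorem 1 (sharp resolvent bound).** For all small $\nu$,

$$C^{-1}\nu^{-1/3}\le\sup_{\|g\|=1}\|\nabla u_\nu\|\le C\nu^{-1/3}.$$

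**Theorem 2 (vanishing viscosity).** Let $g\in H^1(\Omega;\mathbb C^2)$. There are $u_0\in L^2(\Omega)$ and, for each attractor, a function $m_\gamma\in L^2_{\rm loc}(0,\infty)$ with $m_\gamma(\mu_\gamma\xi)=m_\gamma(\xi)$, such that the following hold as $\nu,\varepsilon\to0$.

**(a)** $u_\nu\to u_0$ in $L^2(\Omega)$.

**(b)** The dissipation rate converges:
$$D_\nu\to D_0:=\frac1{4\pi}\sum_\gamma\int_1^{1/\mu_\gamma}|m_\gamma(\xi)|^2\frac{d\xi}\xi .$$

**(c)** On $S_{\gamma,k}$ define
$$\Psi_{\gamma,k}=\frac{(-1)^k\kappa_k}{2\pi}\int_0^\infty e^{i\kappa_k\sigma\xi-\nu\tau|\xi|^3}m_\gamma(\xi)\,d\xi. \tag{5}$$
Then
$$\nu^{1/6}\Big\|\nabla u_\nu-\sum_{\gamma,k}1_{S_{\gamma,k}}\Psi_{\gamma,k}\nabla\sigma\Big\|+\nu^{1/2}\Big\|Au_\nu-\sum_{\gamma,k}1_{S_{\gamma,k}}\partial_\sigma\Psi_{\gamma,k}\Big\|\to0. \tag{6}$$

**(d)** $u^\varepsilon\to u_0$ in $L^2(\Omega)$, and $D^\varepsilon\to D_0$.

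**(e)** $D_0>0$ for all $g$ outside a proper closed subspace of $H^1$. If $\Omega$ is simply connected, then
$$D_0\ge\sum_\gamma\frac{\pi}{\log(1/\mu_\gamma)}\Big|\oint_\gamma g_2\,dx-g_1\,dy\Big|^2 .$$

Thus, in a simply connected container, any force with nonzero circulation around an attractor causes anomalous dissipation. If $D_0>0$, part (c) shows that the energy has exact order $\nu^{-1/3}$. Energy and dissipation concentrate within distance $O(\nu^{1/3})$ of the attractors, and the wall layers contribute nothing in the limit.

Part (d) identifies $u_0$ with the limiting absorption solution. To our knowledge, even the existence of that solution is new for containers with holes or concave characteristic points.

**Theorem 3 (formation time).** Let $\mathbf F\in H^1$. Let $Z(t)=(v,\theta)$ solve (1) with $Z(0)=0$, and let $u(t)$ be its stream function. Let $e^{-i\lambda t}Z_\nu$ be the time-harmonic solution. Then $\sup_{t\ge0}\|Z(t)\|\le C\nu^{-1/6}$. Moreover, as $\nu\to0$ with $t=t(\nu)$:

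* if $\nu^{1/3}t\to0$, then $\nu^{1/6}\|Z(t)\|\to0$;
* if $\nu^{1/3}t\to\infty$, then $\nu^{1/6}\|Z(t)-e^{-i\lambda t}Z_\nu\|\to0$ and $t^{-1}\int_0^t\nu\|Au(t')\|^2dt'\to D_0$.

We obtain no rate of convergence. We also do not extend the $\nu$-independent eigenvalue-free region of [JW] beyond analytic domains.

**Method.** We do not analyse the boundary layers at singular points. By (D2), boundary data can be carried to an attractor along rays that never reflect at such a point (§2). A flux identity lets us make the resulting inviscid solution almost outgoing (§3). We then smooth it at scale $\nu^{1/3}$ and impose the no-slip condition by a cutoff at scale $\nu^{1/2}$, in the spirit of Kato [K] (§4). The error is small enough for (3) and duality to finish the proof (§5).

## 2. Inviscid ray solutions

A *vertical chart* is a rectangle in which $\Omega$ is one side of a Lipschitz graph over the $x$-axis. Horizontal charts are defined similarly. By (G), charts cover $\Gamma$.

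A *vertical strip* is a set $S=\{x\in I,\ \varphi_-(x)<y<\varphi_+(x)\}\subset\Omega$ whose two ends are arcs of $\Gamma$ compactly contained in vertical charts. A *strip wave* is a function $b(x)1_S$, with $b\in H^1(\mathbb R)$ compactly supported in the open interval $I$, or its horizontal analogue. Strip waves belong to $H^1(\Omega)$ and are annihilated by $P$.

For an attractor $\gamma$ and $\beta\in H^1_0(-1,1)$, extended by zero, define the *beam*

$$\mathcal B_\gamma\beta=\sum_{k=0}^{p-1}(-1)^kH(s_k)1_{S_k},\qquad H(s)=\sum_{j\ge0}\beta(\mu^{-j}s).$$

This is an $L^2$-convergent sum of strip waves. Its boundary values cancel near $q_k$ for $0<k<p$. Near $q_0$ they equal $H(s_0)-H(s_0/\mu)=\beta(s_0)$.

A **ray solution** is a finite sum

$$u=W+\sum_ib_i1_{S^i}+\sum_\gamma\mathcal B_\gamma\beta_\gamma,\qquad W\in C^\infty(\overline\Omega), \tag{7}$$

whose boundary values are locally constant and vanish on the outer component. We regard the decomposition as part of the data. Ray solutions form a vector space, and $Pu=PW$. We call $u$ *homogeneous* if $W$ is constant.

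**Lemma 1.** For $g\in C_c^\infty(\mathbb R^2;\mathbb C^2)$ supported in a fixed disc, there is $Tg\in C^\infty(\overline\Omega)$ with $PTg=f_g$ and

$$\|Tg\|_{H^j(\Omega)}\le C\|g\|_{H^j}\quad(j=0,1,2),\qquad \|\nabla^jTg\|_{L^2(\Gamma)}\le C\|g\|_{H^j}\quad(j=0,1).$$

It has the form $Tg=W_1+W_2$, with $\partial_yW_1=-g_1$ and $\partial_xW_2=-g_2$.

*Proof.* Start with $W^0=-\int_{-\infty}^yg_1$. Let $q=(x_q,y_q)\in\Gamma$ have a vertical tangent. Let $\Omega_q$ be the component of $\Omega\cap\{|x-x_q|<r\}$ adjacent to $q$. By (D2), as $r\to0$ its closure shrinks to the union of $q$ and the closed vertical chords ending at $q$. So for small $r$ it contains no other singular point.

For each such $q$, subtract $\chi(x)W^0(x,y_q)1_{\Omega_q}$ from $W^0$, where $\chi\in C_c^\infty(x_q-r,x_q+r)$ equals $1$ near $x_q$. Call the result $W_1$. Then

$$\partial_yW_1=-g_1,\qquad \big\|\sup_y|\partial_x^jW_1|\big\|_{L^2(dx)}\le C\|g\|_{H^j}.$$

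Together with the trace theorem for $g_1$, this gives all the bounds except those for $\partial_x^jW_1$ on $\Gamma$ near the points $q$. There $W_1=-\int_{y_q}^yg_1$, so

$$|\partial_x^jW_1|^2\le|y-y_q|\int|\partial_x^jg_1(x,y')|^2dy'.$$

Nonzero curvature gives $|y-y_q|\,d\Gamma\le C|dx|$, which proves the remaining bounds. Construct $W_2$ symmetrically. ∎

**Lemma 2.** Every $\psi\in H^1(\Gamma)$ is the boundary value of a sum $\sum b_i1_{S^i}+\sum\mathcal B_\gamma\beta_\gamma$. The strips, and compact sets supporting the $b_i$, are independent of $\psi$. The linear maps $\psi\mapsto b_i,\beta_\gamma$ are bounded in both $L^2$ and $H^1$.

*Proof.* From each $q\in\Gamma$ there is an infinite ray leaving in the direction of a chart at $q$. If $q$ is singular, this follows from (G) and (D2). If $q$ is regular, (D2) prevents both rays from $q$ from being finite.

By (D3), after finitely many reflections this ray reaches the arc $\{|s_0|<1\}$ near the base point $q_0$ of an attractor. Let $\psi$ be supported near $q$. A strip wave along the first chord matches $\psi$ and leaves data to be cancelled at the other end. Repeat along the ray, and finish with a beam.

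The transfers are bi-Lipschitz changes of variable, so they are bounded in $L^2$ and $H^1$. A finite partition of unity completes the proof. ∎

Applying Lemma 2 to $-Tg|_\Gamma$ gives, for each smooth $g$, a ray solution with $Pu=f_g$.

**Amplitudes.** Let $\mathcal H$ be the Hilbert space of families $m=(m_\gamma)$ of functions on $\mathbb R\setminus\{0\}$ with $m_\gamma(\mu_\gamma\xi)=m_\gamma(\xi)$, normed by

$$\|m\|^2=\sum_\gamma\int_{1<|\xi|<1/\mu_\gamma}|m_\gamma|^2\frac{d\xi}{|\xi|}.$$

Write $m^-=1_{\xi<0}\,m$ for the *incoming part*, and $\mathcal H^-$ for the space of incoming parts. With the convention $\hat f(\xi)=\int e^{-is\xi}f\,ds$, define the *amplitude* of (7) by

$$m_\gamma(u)(\xi)=\sum_{j\in\mathbb Z}\widehat{\beta_\gamma'}(\mu^j\xi).$$

The series converges, because $\widehat{\beta'}(r\,\cdot)$ has norm $O(\min(r,r^{-1/2}))$ on $1<|\xi|<1/\mu$. The terms with $j\ge0$ sum to $\widehat{H'}$, so

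$$m_\gamma(u)-\widehat{H'}\in L^2(\mathbb R). \tag{8}$$

Unfolding the sum gives

$$\int_{1<|\xi|<1/\mu}m_\gamma(u)\frac{d\xi}\xi=i\int\hat\beta_\gamma=2\pi i\,\beta_\gamma(0). \tag{9}$$

## 3. Removing the incoming part

**Proposition 3.** The incoming parts $m^-(u)$ of homogeneous ray solutions are dense in $\mathcal H^-$.

We use two standard facts about $f\in H^{1/2}(\mathbb R)$. Both follow by extending $f$ to an $H^1$ function on the upper half-plane $\mathbb H$.

**(i)** $\int_0^\infty|f(r)-f(-r)|^2\,dr/r<\infty$. To see this, integrate the gradient over semicircles.

**(ii)** Let $\chi$ be smooth, zero near $(-\infty,0]$, and equal to $1$ near $+\infty$. Then $\chi(\log|r|/\log t)f\to0$ in $H^{1/2}$ as $t\to0$. Indeed, the radial extension of the cutoff has shrinking support and gradient $O(|z|^{-1}|\log|z||^{-1})$. By the two-dimensional Hardy inequality, $f/(|z|\log|z|)$ is square integrable near $0$.

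Near any $q\in\Gamma$ we use the bi-Lipschitz coordinate $r=\pm|x-x(q)|^{1/d}$ on $\Gamma$. The sign records the side of $q$. We take $d=2$ at vertical tangencies and $d=1$ elsewhere.

*Proof of Proposition 3.* Suppose that $n\in\mathcal H^-$ is orthogonal to all these incoming parts. We show that $n=0$.

**Step 1: a function on the boundary.** Define holomorphic functions $N=N_\gamma$ on $\mathbb H$, up to constants, by

$$N'(z)=\int_{-\infty}^0e^{-iz\xi}\,\overline{n_\gamma(\xi)}\,d\xi .$$

The form $dN$ is invariant under $z\mapsto\mu z$. Plancherel's theorem on the fundamental domain $\{\mu<\operatorname{Im}z\le1\}$ gives

$$\int_{\mathbb H/\mu^{\mathbb Z}}|N'|^2=\pi\int(e^{-2\mu|\xi|}-e^{-2|\xi|})|n_\gamma|^2\frac{d\xi}{|\xi|}=\pi\|n_\gamma\|^2, \tag{10}$$

where the last integral telescopes. A half-annulus is also a fundamental domain, so the boundary value of $N$ lies in $H^{1/2}_{\rm loc}(\mathbb R\setminus\{0\})$. It lies in $L^2_{\rm loc}(\mathbb R)$ because $N'\in H^{-1}(\mathbb R)$. Unfolding gives

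$$\langle m(u),n\rangle=-i\sum_\gamma\int\beta_\gamma\,dN_\gamma.$$

For $\psi\in H^1(\Gamma)$, choose any representation of $\psi$ by strip waves and beams, and put $\Lambda(\psi)=\sum_\gamma\int\beta_\gamma\,dN_\gamma$. Orthogonality shows that $\Lambda$ is well defined and vanishes on locally constant functions. By Lemma 2 it is bounded. Hence there is $\Phi\in L^2(\Gamma)$ with

$$\Lambda(\psi)=\int_\Gamma\psi\,d\Phi:=-\int_\Gamma\Phi\,d\psi,$$

where $\Gamma$ is oriented as the boundary of $\Omega$.

The two ends of a strip have opposite orientations. Testing with strip waves therefore shows that

$$\text{the values of }\Phi\text{ at the two ends of any strip differ by a constant.} \tag{11}$$

The coordinate $s_k$ at $q_k$ has orientation $(-1)^k$. Testing with beams gives $\Phi=N(s_0)+\text{const}$ near $q_0$. By (11), $\Phi=N(s_k)+\text{const}$ on each end of $S_k\cap\{|s_k|<1\}$.

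Following the rays used in Lemma 2, we conclude that $\Phi\in H^{1/2}$ near every point of $\Gamma$ that is not a vertex of an attractor. This includes all singular points.

**Step 2: removing the constants in (11).** Let $\Sigma$ be the finite set consisting of the singular points and the other ends of the vertical chords ending at them. It contains no vertex of an attractor. Exchanging the ends of vertical chords defines a smooth orientation-reversing involution $\iota$ of $\Gamma\setminus\Sigma$. We claim that there is a function $F$ on $\Gamma$ with

$$F-\Phi\ \text{ locally constant on }\Gamma,\qquad F\circ\iota=F .$$

By (D2), every vertical chord has a regular end. Near the chord, transport $\Phi$ vertically from that end. By (11), these functions of $x$ differ by locally constant functions on overlaps. They define a function $F$ on $\Omega$, possibly multivalued with additive periods. We show that near each $q\in\Gamma$ some branch has boundary values $\Phi$.

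If $x$ is monotone along $\Gamma$ at $q$, then $q$ lies on the end of a vertical strip, and (11) applies.

Otherwise $x|_\Gamma$ has a strict extremum at $q$. For a local branch, $F-\Phi$ equals constants $c_\pm$ on the two sides $\pm r>0$. By (i), $\Phi(r)-\Phi(-r)\in L^2(dr/r)$ near $0$. The same holds for $F(r)-F(-r)$:

* At a convex extremum, the points $\pm r$ are joined by a chord, so the difference vanishes.
* At a concave extremum, $F=F_+(x)$ above $q$ and $F=F_-(x)$ below $q$. Both functions are in $H^{1/2}$ near $x(q)$, since they are transported from the regular ends of the two vertical chords at $q$. They agree on one side of $x(q)$. Apply (i) to $F_+-F_-$ and use $|dx|/|x-x(q)|\asymp dr/r$.

Thus $c_+-c_-\in L^2(dr/r)$, which forces $c_+=c_-$.

The branches with boundary values $\Phi$ patch together on a collar of $\Gamma$. Loops in the collar generate $H_1(\Omega)$, so $F$ has no periods. Its boundary values prove the claim. In the same way we obtain a function $G$ for horizontal chords.

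**Step 3: a flux identity.** Fix an even $\zeta_0\in C_c^\infty(-1,1)$ with small support and equal to $1$ near $0$. Let $\zeta_{\rm v}$ be the boundary value of the sum of $\zeta_0(s_k)1_{S_k}$ over all vertical attractor chords. Define $\zeta_{\rm h}$ in the same way from the horizontal ones.

Let $\chi_t$ equal $\chi(\log|x-x(q)|/\log t)$ near each $q\in\Sigma$ and vanish elsewhere on $\Gamma$. For small $t$, the function $(1-\zeta_{\rm v}-\chi_t)\bar F$ is $\iota$-invariant and vanishes near $\Sigma$ and near the attractor vertices. Its integral against $d\Phi=dF$ is therefore zero, since $\iota$ reverses orientation. Letting $t\to0$ and using (ii), we get

$$\int_\Gamma(1-\zeta_{\rm v})\bar F\,d\Phi=0,\qquad\text{and likewise}\qquad\int_\Gamma(1-\zeta_{\rm h})\bar G\,d\Phi=0 .$$

Since $F-G$ is locally constant, subtraction gives

$$\int_\Gamma(\zeta_{\rm v}\bar F-\zeta_{\rm h}\bar G)\,d\Phi=0. \tag{12}$$

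All these pairings make sense, because the test functions are in $H^{1/2}$ and are constant near the attractor vertices.

We compute the contribution of one attractor to (12). On both ends of $S_k\cap\{|s_k|<1\}$, the function $F$ (for even $k$) or $G$ (for odd $k$) equals $N(s_k)+\alpha_k$ for one constant $\alpha_k$. Put

$$I=\int\zeta_0\,dN=\int\zeta_0(s/\mu)\,dN.$$

For $0<k<p$, the vertex $q_k$ contributes $(\bar\alpha_k-\bar\alpha_{k-1})I$. The vertex $q_0$ contributes $(\bar\alpha_0-\bar\alpha_{p-1})I+\int_{\mathbb R}\psi\,dN$, where

$$\psi(z)=\zeta_0(|z|)\overline{N(z)}-\zeta_0(|z|/\mu)\overline{N(z/\mu)} .$$

The multiples of $I$ cancel. The function $\psi\in H^1(\mathbb H)$ has bounded support and is constant near $0$. The pullbacks of $d\psi$ by the dilations $\mu^j$, $j\in\mathbb Z$, telescope to $d\bar N$. By Stokes' theorem and (10),

$$\int_{\mathbb R}\psi\,dN=\int_{\mathbb H}d\psi\wedge dN=\int_{\mathbb H/\mu^{\mathbb Z}}d\bar N\wedge dN=2\pi i\|n_\gamma\|^2 .$$

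So (12) says that $2\pi i\|n\|^2=0$. ∎

## 4. Viscous approximate solutions

Put $h=\nu^{1/3}$ and $\delta=\nu^{1/2}=h^{3/2}$. Let $\Omega_\delta$ be the set of points of $\Omega$ within distance $\delta$ of $\Gamma$. Let $\rho_h$ be an even, compactly supported smooth mollifier at scale $h$. Define

$$[e]=\|e\|_{H^{-1}(\mathbb R)}+h^2\|e\|_{H^1(\mathbb R)},\qquad \mathcal K(W)=\delta^{3/2}\|\nabla W\|_{L^2(\Gamma)}+\nu\|\nabla^2W\|_{L^2(\Omega_\delta)} .$$

### 4.1 Imposing the boundary conditions

**Lemma 4.** Let $W\in H^2(\Omega)$ have trace $c+\sum_ie^i$, a finite sum, where $c$ is locally constant and zero on the outer component. Suppose that each $e^i$ is supported in a fixed compact subset of a chart, and regard it as a function of the graph variable. Put $\mathcal E=\mathcal K(W)+\sum_i[e^i]$. Then for small $h$ there is $w\in V$ with

$$\|L_\nu(w-W)\|_{V^*}+\sum_{k=0}^2h^{k+1}\|w-W\|_{H^k}\le C\mathcal E .$$

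*Proof.* Consider one $e=e^i$, say in a vertical chart. Put $h_j=2^{-j}h$ and $d_j=8^{-j}$. Let $J$ be the largest index with $h_J\ge\delta$. Then $d_j\ge h_j$ for $j\le J$.

Set $e_0=\rho_h*e$ and $e_j=(\rho_{h_j}-\rho_{h_{j-1}})*e$ for $1\le j\le J$. Since $\rho$ is even,

$$\|e_j\|_{H^k}\le Ch_j^{1-k}h^{-2}\mathcal E\quad(-1\le k\le2),\qquad\Big\|e-\sum_{j\le J}e_j\Big\|\le C\delta h^{-2}\mathcal E .$$

Choose smooth $\chi_j$ equal to $1$ near the graph, supported within a small fixed multiple of $d_j$ of it, with $|\nabla^k\chi_j|\le Cd_j^{-k}$. For $k=0,1,2$,

$$h^{k+1}\|e_j(x)\chi_j\|_{H^k}\le C(h/h_j)^{k-1}d_j^{1/2}\mathcal E\le C2^{-j/2}\mathcal E .$$

Write $e_j=E_j+E_j'$ with $\|E_j\|=\|e_j\|_{H^{-1}}$. For $\phi\in V$,

$$\langle P(e_j\chi_j),\phi\rangle=-\int e_j\,\partial_y\chi_j\,\bar\phi_x=\int E_j\,(\partial_x-1)\big(\partial_y\chi_j\,\bar\phi_x\big).$$

Since $\phi_x\in H_0^1$, its $L^2$ norm on the layer supporting $\chi_j$ is at most $Cd_j\|\phi\|_{H^2}$. Hence

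$$\|P(e_j\chi_j)\|_{V^*}\le Cd_j^{-1/2}\|E_j\|\le C2^{-j/2}\mathcal E .$$

Finally, $\mathcal K(e_j\chi_j)\le C\delta^{3/2}h^{-2}\mathcal E=Ch^{1/4}\mathcal E$, and $J=O(|\log h|)$.

Subtract all the functions $e_j\chi_j$ from $W$, for every $i$, and call the result $W'$. This correction obeys the required bound, and

$$\delta^{1/2}\|W'-c\|_{L^2(\Gamma)}+\mathcal K(W')\le C\mathcal E.$$

Extend $c$ to be locally constant near $\Gamma$. Integrating from the boundary in the chart directions gives, for a small fixed $c_0>0$,

$$\sum_{k=0}^2\delta^k\|\nabla^k(W'-c)\|_{L^2(\Omega_{c_0\delta})}\le C\mathcal E .$$

Take $w=W'-\chi^\delta(W'-c)$, where $\chi^\delta$ equals $1$ near $\Gamma$, vanishes outside $\Omega_{c_0\delta}$, and satisfies $|\nabla^k\chi^\delta|\le C\delta^{-k}$. Then $w\in V$. The last correction also obeys the required bound, because $\|L_\nu f\|_{V^*}\le C(\|f\|+\delta^2\|f\|_{H^2})$. ∎

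### 4.2 Smoothing a ray solution

Let $h^{1/2}\le\eta\le1$. We say that (7) has *size $\eta$* if all $W,b_i,\beta_\gamma$ have $L^2$ norm $O(1)$ and $H^1$ norm $O(\eta^2/h)$, and

$$h\|\nabla W\|_{L^2(\Gamma)}+h^2\|W\|_{H^2}=O(\eta^2).$$

A fixed ray solution has size $h^{1/2}$. The only other value we use is $\eta=1$.

With $D=-i\partial_s$, put $U(s,\tau)=e^{-\tau|hD|^3}H$ for each attractor. Let $\Pi_-$ be the projection to negative frequencies. Fix $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, so that $\zeta H=H$. Define

$$\tilde u=W+\sum_i(\rho_h*b_i)1_{S^i}+\sum_{\gamma,k}(-1)^kW_{\gamma,k},\qquad W_{\gamma,k}=\zeta(s_k)U_\gamma(s_k,\tau)1_{S_{\gamma,k}}. \tag{13}$$

The last sum is a version of Ogilvie's inner solution [O, §3.5].

**Proposition 5.** If $u$ has size $\eta$, there is $w\in V$ with

$$\sum_{k=0}^2h^k\|w-\tilde u\|_{H^k}\le C\eta^{3/2}, \tag{14}$$

$$\|L_\nu w-Pu\|_{V^*}\le C_0\,\nu\sum_\gamma\sup_\tau\|\Pi_-\partial_s^2U_\gamma\|+Ch\eta^{3/2}, \tag{15}$$

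$$\|w-u\|+h\|w\|_{H^1}+h^2\|w\|_{H^2}+h^{-1}\|L_\nu w-Pu\|_{V^*}\le C\eta. \tag{16}$$

Here $C_0$ is independent of $u$. The constant $C$ depends only on the strips, the supports of the $b_i$, and the constants in the definition of size.

*Proof.* **Multiplier bounds.** Let $M$ be bounded and Lipschitz, with $M(0)=0$. Then

$$\|M(hD)\beta(\cdot/r)\|\le Cr^{1/2}\min(1,\eta^2/r).$$

Summing over $r=\mu^j$ gives $\|M(hD)H\|\le C\eta$. Also $\|sH\|_{H^1}\le C\|\beta\|_{H^1}$, so the identity

$$sM(hD)H=M(hD)(sH)+ihM'(hD)H$$

gives $\|sM(hD)H\|\le C\eta^2$.

Write $U-H=h\partial_sY$, where $Y=M(hD)H$ with $M(\xi)=(e^{-\tau|\xi|^3}-1)/(i\xi)$. Let $Q$ be any of

$$U-H,\qquad Y,\qquad Y_\tau,\qquad (h\partial_s)^i\partial_\tau^jU\quad(1\le i+j\le2).$$

Put $Q^*(s)=\sup_\tau|Q(s,\tau)|$, with $\tau$ in a fixed compact interval of $(0,\infty)$. The bounds above apply to $Q$ and $Q_\tau$. The Sobolev inequality in $\tau$ gives

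$$\|Q^*\|\le C\eta,\qquad\|sQ^*\|\le C\eta^2,\qquad\|Q^*\|_{L^1}\le C\eta^{3/2}. \tag{17}$$

The third bound follows from the first two. Note that $U=U-H$ on the support of $\zeta'$.

**Interior error.** Write $W_k=W_{\gamma,k}$ and $\kappa=\kappa_k$. By (17),

$$\partial_\sigma^2W_k=\kappa^2\zeta U_{ss}+O_{L^2}(h^{-2}\eta^2),\qquad\|\nabla\partial_lW_k\|\le Ch^{-1}\eta\le Ch^{-2}\eta^2. \tag{18}$$

Let $\phi\in V$ with $\|\phi\|_{H^2}=1$. Since $\nabla\phi\in H_0^1$,

$$\int\partial_\sigma^2W_k\,\partial_l\nabla\bar\phi=\int\partial_\sigma\partial_lW_k\,\partial_\sigma\nabla\bar\phi.$$

Therefore

$$i\nu\int AW_k\,A\bar\phi=i\nu\kappa^2\int_{S_k}\zeta U_{ss}\bar\phi_{\sigma\sigma}+O(h\eta^2).$$

Next, $\partial_lW_k=h\kappa^3(\zeta/s_k')\,\partial_\sigma Y_\tau$. Two integrations by parts give

$$\langle PW_k,\phi\rangle=h\kappa^3\int_{S_k}Y_\tau\,\partial_\sigma\Big(\frac\zeta{s_k'}\bar\phi_\sigma\Big)=h\kappa^2\int_{S_k}\zeta Y_\tau\bar\phi_{\sigma\sigma}+O(h\eta^{3/2}).$$

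Here we used (17) and $\sup_\sigma\int|\phi_\sigma|\,dl\le\|\phi_{\sigma\sigma}\|_{L^1}$. The two main terms cancel at positive frequencies:

$$Y_\tau+ih^2U_{ss}=ih^2(D|D|-D^2)U=2ih^2\Pi_-U_{ss}.$$

Thus

$$\langle L_\nu W_k,\phi\rangle=2i\nu\kappa^2\int_{S_k}\zeta\,\Pi_-U_{ss}\,\bar\phi_{\sigma\sigma}+O(h\eta^{3/2}).$$

The viscous terms of $W$ and of the mollified strip waves are $O(h\eta^2)$ in $V^*$. So $\tilde u$ satisfies (15).

**Boundary error.** On an end of $S_k$, $\tau$ is a smooth function $\tau(s)$. Put

$$e(s)=\zeta(s)U(s,\tau(s))-U(s,\tau(0)).$$

Since $|1-\zeta(s)|+|\tau(s)-\tau(0)|\le C|s|$, the bounds (17) give

$$\|e\|+h\|e\|_{H^1}\le C\eta^2. \tag{19}$$

Similarly, $E=h\big(\zeta Y(s,\tau(s))-Y(s,\tau(0))\big)$ satisfies $\|E\|\le Ch\eta^2$. The difference

$$E'-e=h\zeta'Y+h\zeta\tau'Y_\tau$$

has $L^1$ norm $O(h\eta^{3/2})$. As $L^1(\mathbb R)\subset H^{-1}(\mathbb R)$, we get $[e]\le Ch\eta^{3/2}$.

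Up to such errors, we may drop $\zeta$ and freeze $\tau$ at each vertex. The two contributions at $q_k$ then cancel for $0<k<p$. At $q_0$, the relation $\mu^3\tau_p=\tau_0$ gives

$$U(s,\tau_0)-U(s/\mu,\tau_p)=e^{-\tau_0|hD|^3}\beta .$$

Moreover,

$$[e^{-\tau_0|hD|^3}\beta-\beta]+[\rho_h*b_i-b_i]\le Ch\eta^2.$$

The total error at each vertex is compactly supported, and passing from $s$ to the graph variable is a smooth change of coordinate. So $\tilde u$ has a trace of the form required in Lemma 4, with $\sum[e^i]\le Ch\eta^{3/2}$.

**Slip error.** On the support of $W_k$, each chord of $S_k$ meets $\Omega_\delta$ in length $O(\delta)$. By (17),

$$\mathcal K(W_k)\le C\big(\delta^{3/2}h^{-1}+\nu\delta^{1/2}h^{-2}\big)\eta\le Ch^{5/4}\eta\le Ch\eta^{3/2}.$$

The other terms of (13) have $\mathcal K=O(h\eta^2)$.

Lemma 4 now gives (14) and (15). These two bounds and (17) imply (16). ∎

## 5. Proofs of Theorems 1 and 2

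### 5.1 Uniform estimates and Theorem 1

If $\|g\|=1$, extend $g$ by zero and put $\eta=1$. If $\|g\|_{H^1}=1$, take a compactly supported $H^1$ extension and put $\eta=h^{1/2}$. In both cases mollify at scale $h$ to get $g^h$. Then

$$\|f_g-f_{g^h}\|_{V^*}\le C\|g-g^h\|_{H^{-1}(\mathbb R^2)}\le Ch\eta^2 .$$

Lemmas 1 and 2 give a ray solution of size $\eta$ with forcing $f_{g^h}$. By (16),

$$u_\nu=w+R_\nu r,\qquad\|r\|_{V^*}\le Ch\eta. \tag{20}$$

Using (3) and (16) in the two cases, we obtain

$$\|R_\nu f_g\|_{H^2}\le Ch^{-2}\|g\|,\qquad\|R_\nu f_g\|_{H^2}\le Ch^{-3/2}\|g\|_{H^1}.$$

The bilinear form $\langle L_\nu u,\bar\phi\rangle$ is symmetric on $V$. Hence, for any $r\in V^*$,

$$\int g\cdot\nabla R_\nu r=\langle r,\overline{R_\nu f_g}\rangle.$$

Every $f\in L^2(\Omega)$ acts on $V_1$ as some $f_g$ with $\|g\|_{H^1}\le C\|f\|$. To see this, extend $f$ by zero, extend test functions by constants, and take $-g$ to be the gradient of the Newtonian potential of $f$. Duality and (3) now give

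$$\|R_\nu r\|_\nu\le Ch^{-3/2}\|r\|_{V^*},\qquad\text{where }\ \|f\|_\nu:=\|f\|+h^{1/2}\|f\|_{H^1}+h^{3/2}\|f\|_{H^2}. \tag{21}$$

Inserting this in (20) yields

$$\|\nabla u_\nu\|\le Ch^{-1}\|g\|,\qquad\|u_\nu\|_\nu\le C\|g\|_{H^1}. \tag{22}$$

The first inequality is the upper bound of Theorem 1.

For the lower bound, take $\psi=h^{1/2}\varphi(\sigma/h,l)$ along an attractor chord, with $0\ne\varphi\in C_c^\infty(\mathbb R\times(0,\ell_k))$. For small $h$ we have $\psi\in C_c^\infty(\Omega)$ and $\|\nabla\psi\|\asymp1$, while

$$L_\nu\psi=f_g\quad\text{with}\quad\|g\|\le C\big(\|\psi_l\|+\nu\|\nabla^3\psi\|\big)\le C_\varphi h. \tag{23}$$

This proves Theorem 1. ∎

### 5.2 Theorem 2(a)–(c)

For $m\in\mathcal H$, define $\Psi_{\gamma,k}[m]$ by (5), integrating over all of $\mathbb R$. By Plancherel's theorem and $d\tau=\kappa_k^3dl$,

$$\begin{aligned}\nu\sum_k\int_0^{\ell_k}\!\!\int_{\mathbb R}|\partial_\sigma\Psi_{\gamma,k}|^2d\sigma\,dl&=\frac\nu{2\pi}\int_{\tau_0}^{\tau_0/\mu^3}\!\!\int\xi^2e^{-2\nu\tau|\xi|^3}|m_\gamma|^2d\xi\,d\tau\\&=\frac1{4\pi}\int\big(e^{-2\nu\tau_0|\xi|^3}-e^{-2\nu\tau_0|\xi/\mu|^3}\big)|m_\gamma|^2\frac{d\xi}{|\xi|}=\frac{\|m_\gamma\|^2}{4\pi}.\end{aligned} \tag{24}$$

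Similarly, $h\|\Psi_{\gamma,k}\|^2\asymp\|m_\gamma\|^2$ on $\mathbb R\times(0,\ell_k)$.

The rescaled profile $h\Psi_{\gamma,k}(h\sigma,l)$ and its $\sigma$-derivative are the images of $m(\cdot/h)$ under fixed bounded maps from $\mathcal H$ to $L^2(d\sigma\,dl)$. Here $l$ ranges over its values on $S_k$. By periodicity, the dilates of $m$ form a relatively compact subset of $\mathcal H$. So the rescaled profiles range over a relatively compact subset of $L^2$.

Approximating that set by finitely many continuous, compactly supported functions justifies the following operations, with errors $o(1)$ in the normalization of (6):

* replacing $\kappa_k\sigma$ by $s_k(\sigma)$ and inserting $\zeta$;
* replacing $S_k$ by $\mathbb R\times(0,\ell_k)$;
* treating the profiles of different chords as orthogonal.

Fix a ray solution $u$, and let $w_\nu$ be given by Proposition 5 with $\eta=h^{1/2}$. By (8), replacing $\widehat{H'}$ by $m_\gamma(u)$ changes $U_s$ by $O(1)$ and $U_{ss}$ by $O(h^{-1})$ in $L^2$. So (13), (14), (17) and (18) show that $w_\nu$ satisfies (6) with the profiles $\Psi[m(u)]$. Using also (15), (16), (21) and (24), we get

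$$w_\nu\to u\ \text{ in }L^2,\qquad\nu\|Aw_\nu\|^2\to\frac{\|m(u)\|^2}{4\pi},\qquad\limsup_{\nu\to0}\|R_\nu Pu-w_\nu\|_\nu\le C\|m^-(u)\|. \tag{25}$$

The constant is independent of $u$. Combined with (22), this shows that every ray solution with $Pu=f_g$ satisfies

$$\|u\|+\|m(u)\|\le C\big(\|g\|_{H^1}+\|m^-(u)\|\big). \tag{26}$$

Now let $g\in H^1$, and choose smooth $g^j\to g$ in $H^1$. Lemmas 1 and 2 and Proposition 3 give ray solutions $u^j$, with smooth parts $Tg^j+\text{const}$, such that

$$Pu^j=f_{g^j},\qquad \|m^-(u^j)\|\to0.$$

Applying (26) to differences shows that $u^j\to u_0$ in $L^2$ and $m(u^j)\to m$ in $\mathcal H$, for some $u_0$ and some $m$ with $m^-=0$. By (22) and (25),

$$\lim_{j\to\infty}\limsup_{\nu\to0}\|u_\nu-w_\nu^j\|_\nu=0 .$$

Parts (a), (b) and (c) follow from the corresponding statements for $w_\nu^j$.

### 5.3 Theorem 2(e)

By (22) and (b), $\sqrt{D_0}$ is a continuous seminorm on $H^1$. We show that it is not identically zero.

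On one attractor take $\beta=e^{ijs}\varphi(s)$, with $\varphi\in C_c^\infty(-1,1)$ and $\varphi(0)=1$. Choose a smooth $W$ whose trace cancels that of $\mathcal B_\gamma\beta$. Then $u=W+\mathcal B_\gamma\beta$ is a ray solution for $g=(-W_y,0)$.

As $j\to\infty$, we have $\|m^-(u)\|\to0$, while (9) keeps $\|m(u)\|$ bounded below. For large $j$, (25) gives

$$\sqrt{D_0}\ge(4\pi)^{-1/2}\|m(u)\|-C\|m^-(u)\|>0 .$$

Now let $\Omega$ be simply connected, so that the solutions $u^j$ of §5.2 have zero boundary values. Apply the functional $\psi\mapsto\sum_{k=0}^{p-1}(-1)^k\psi(q_k)$ to the boundary value of each term in (7). It annihilates constants, strip waves, and the beams of other attractors. On $\mathcal B_\gamma\beta_\gamma^j$ it gives $\beta_\gamma^j(0)$. On $Tg^j=W_1+W_2$ it gives $\oint_\gamma g_1^jdy-g_2^jdx$.

Using (9) and letting $j\to\infty$, we find

$$\int_1^{1/\mu_\gamma}m_\gamma\frac{d\xi}\xi=2\pi i\oint_\gamma g_2\,dx-g_1\,dy .$$

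The Cauchy–Schwarz inequality gives the stated lower bound.

### 5.4 Theorem 2(d)

Let $L^\varepsilon:V_1\to V_1^*$ be the operator in (4). For $f\in H^1(\Omega)$ and $\phi\in V_1$ we have $\int f_y\bar\phi_x=\int f_x\bar\phi_y$. Hence $L^\varepsilon$ is complex symmetric, and its inverse $R^\varepsilon$ has norm $O(\varepsilon^{-1})$.

Put $h=\varepsilon$ and $\eta=h^{1/2}$. Define $\tilde u$ by (13), without mollifying the $b_i$, and now with

$$U=e^{-\tau|hD|}H,\qquad\tau=\tau_k+\kappa_kl,\qquad\tau_{k+1}=\tau_k+\kappa_k\ell_k,\qquad\tau_p=\tau_0/\mu .$$

The bounds (17) hold for $U-H$, $U_\tau$, $hU_s$ and $hU_{s\tau}$, because their multipliers are again bounded, Lipschitz, and zero at the origin. Thus (19) holds. With $\tau$ frozen, the boundary values cancel as before, leaving $e^{-\tau_0|hD|}\beta$ at $q_0$. So all boundary errors satisfy

$$\|e\|+\varepsilon\|e\|_{H^1}\le C\varepsilon.$$

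Remove each error by subtracting $e\chi_0$, with the fixed cutoff $\chi_0$ from Lemma 4. This produces $w^\varepsilon\in V_1$, at a cost

$$\|L^\varepsilon(e\chi_0)\|_{V_1^*}\le C(\|e\|+\varepsilon\|e\|_{H^1})\le C\varepsilon.$$

The friction terms of $W$ and of the strip waves are also $O(\varepsilon)$. For $\|\phi\|_{H^1}=1$,

$$\langle L^\varepsilon W_k,\phi\rangle=\int(-\partial_lW_k+i\varepsilon\partial_\sigma W_k)\bar\phi_\sigma+O(\varepsilon)=2i\varepsilon\kappa_k\int_{S_k}\zeta\,\Pi_-U_s\,\bar\phi_\sigma+O(\varepsilon).$$

All constants are controlled by the $H^1$ norms of $W,b_i,\beta_\gamma$. Applied to the ray solution from Lemmas 1 and 2, this construction gives $\varepsilon^{1/2}\|u^\varepsilon\|_{H^1}\le C\|g\|_{H^1}$, first for smooth $g$ and then by density.

Put $\|f\|_{(\varepsilon)}=\|f\|+\varepsilon^{1/2}\|f\|_{H^1}$. The duality argument of §5.1 now gives

$$\|R^\varepsilon r\|_{(\varepsilon)}\le C\varepsilon^{-1/2}\|r\|_{V_1^*},\qquad\|u^\varepsilon\|_{(\varepsilon)}\le C\|g\|_{H^1}.$$

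For a fixed ray solution $u$ we therefore have $w^\varepsilon\to u$ in $L^2$ and

$$\limsup_{\varepsilon\to0}\|R^\varepsilon Pu-w^\varepsilon\|_{(\varepsilon)}\le C\|m^-(u)\|.$$

By (8) and the compactness argument of §5.2, the frictional dissipation of $w^\varepsilon$ is, up to $o(1)$,

$$\sum_\gamma\frac\varepsilon{2\pi}\int_{\tau_0}^{\tau_0/\mu}\!\!\int e^{-2\varepsilon\tau|\xi|}|m_\gamma(u)|^2d\xi\,d\tau=\frac{\|m(u)\|^2}{4\pi}.$$

These are the analogues of (25). Applying them to the same sequence $u^j$ as in §5.2 proves (d). This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 3

The generator $\mathcal A$ of (1) is the sum of $\nu_*$ times the nonpositive Stokes operator and a bounded skew-adjoint operator. So $B=\mathcal A+i\lambda$ generates a contraction semigroup. If $\psi(t)$ is the stream function of $e^{tB}z$, the energy identity gives

$$\int_0^\infty\nu\|\psi(t)\|_{H^2}^2dt\le C\|z\|^2. \tag{27}$$

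We have $Z(t)=e^{-i\lambda t}(Z_\nu-e^{tB}Z_\nu)$, and $\|Z_\nu\|\le Ch^{-1/2}$ by (22). This gives the uniform bound on $Z(t)$. By (27), the mean dissipation of the transient over $[0,t]$ is $O((ht)^{-1})$. Together with Theorem 2(b), this gives the convergence of the mean dissipation when $ht\to\infty$.

Let $z$ be in the domain of $B$, with stream function $\psi$. Eliminating $\theta$ gives $L_\nu\psi=f_g$ with $\|g\|\le C\|Bz\|$, and also $\|z\|\le C(\|\nabla\psi\|+\|Bz\|)$.

Fix $K\ge1$ and put $\nu'=K^3\nu$. Then $L_{\nu'}\psi=f_g+r$ with $\|r\|_{V^*}\le C\nu'\|\psi\|_{H^2}$. Applying (21) and (22) at viscosity $\nu'$ gives, for small $h$,

$$\|z\|\le C\big(Kh\|\psi\|_{H^2}+(Kh)^{-1}\|Bz\|\big), \tag{28}$$

with $C$ independent of $K$.

Fix $\alpha\in(0,1)$. The functions $\partial_\sigma\varphi$, with $\varphi\in C_c^\infty(\mathbb R\times(0,\ell_k))$, are dense in $L^2(\mathbb R\times(0,\ell_k))$. By (6) and the relative compactness of the rescaled profiles, for small $h$ we can therefore approximate $h^{1/2}Z_\nu$ to within $\alpha$ by a state $z$ with stream function

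$$h^{1/2}\sum_{\gamma,k}\varphi_{\gamma,k}(\sigma/h,l)$$

and buoyancy $v_2/(i\lambda)$. The $\varphi_{\gamma,k}$ can be taken from a finite set independent of $h$. Thus $\|z\|\le C$, and (23) gives $\|Bz\|\le C_\alpha h$.

It follows that

$$h^{1/2}\|Z(t)\|\le2\alpha+\|z-e^{tB}z\|\le2\alpha+C_\alpha ht.$$

Since $\alpha$ is arbitrary, this proves the assertion for $ht\to0$.

Suppose instead that $ht\to\infty$. By (27), at some time $t'\le t$ the stream function of $e^{t'B}z$ satisfies $h\|\psi(t')\|_{H^2}\le C(ht)^{-1/2}$. Also $\|Be^{t'B}z\|\le C_\alpha h$. By (28) and contractivity,

$$h^{1/2}\|e^{tB}Z_\nu\|\le\alpha+\|e^{t'B}z\|\le\alpha+CK(ht)^{-1/2}+CC_\alpha/K .$$

Let first $\nu\to0$, then $K\to\infty$, and then $\alpha\to0$. ∎
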